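# Exceptional quotient singularities in all dimensions, and the sharp form of Thompson's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We complete the classification of exceptional quotient singularities. In dimension $n\ge2$ they exist exactly for $n=2,3,4,5,6,9$. In dimension nine there are exactly two projective groups, one of which is new. We also prove that every finite subgroup of $\mathrm{GL}_n(\mathbb C)$ has a semi-invariant of degree at most $6n$, which is sharp for every even $n$.

## 1. Introduction

Let $V=\mathbb C^n$, let $G\subset \mathrm{GL}(V)$ be finite, and let $\bar G$ be its image in $\mathrm{PGL}(V)$. Let $d(G)$ be the least positive degree of a semi-invariant of $G$.

Suppose $G$ has no reflections. By [CS1], $V/G$ is exceptional in Shokurov's sense if and only if $(\mathbb P^{n-1},D)$ is klt for every $\bar G$-invariant effective $\mathbb Q$-divisor $D\sim_{\mathbb Q}-K_{\mathbb P^{n-1}}$. In that case $G$ is primitive and $d(G)>n$.

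**Known results.**

* Exceptional quotient singularities were classified by Shokurov for $n=2$, by Markushevich and Prokhorov for $n=3$ [MP], and by Cheltsov and Shramov for $n=4,5,6$ [CS1, CS2].
* Cheltsov and Shramov showed that there are none for $n=7$ [CS2], found one example for $n=9$ [CS3], and treated the sporadic groups [CS4]. In [CS3] they left $n=8$ and all $n\ge10$ open, and suggested that there may be no examples for large $n$.
* Thompson [Th] proved $d(G)\le4n^2$ and conjectured $d(G)\le Cn$. Tiep [Ti] proved this with $C=1184036$.

**New results.** Let $E=3^{1+4}\subset\mathrm{SL}_9(\mathbb C)$ be the Heisenberg group. Let $H=2^{1+4}_-.A_5$ be the maximal subgroup of index $27$ in $\mathrm{Sp}_4(3)$. Put
$$G_1=E\rtimes H\ \subset\ G_2=E\rtimes\mathrm{Sp}_4(3)\ \subset\ \mathrm{SL}_9(\mathbb C).$$
The example of [CS3] is $G_2$.

**Theorem A.** *Let $n\ge7$ and let $G\subset\mathrm{GL}_n(\mathbb C)$ be a finite group without reflections. Then $\mathbb C^n/G$ is exceptional if and only if $n=9$ and $\bar G$ is conjugate to $\bar G_1$ or $\bar G_2$.*

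Call $G$ *tensor-decomposable* if $G\subset \mathrm{GL}(A)\otimes\mathrm{GL}(B)$ for some $V=A\otimes B$ with $\dim A,\dim B\ge2$.

**Theorem B.** *Let $n\ge7$ and let $G$ be primitive and tensor-indecomposable. Then $d(G)\le n$, unless $n=9$ and $\bar G$ is conjugate to $\bar G_1$ or $\bar G_2$, in which case $d(G)=12$.*

**Theorem C.** *Every finite $G\subset\mathrm{GL}_n(\mathbb C)$ satisfies $d(G)\le6n$. Equality occurs for every even $n$.*

Thus Tian's invariant satisfies $\alpha_{\bar G}(\mathbb P^{n-1})\le d(G)/n\le6$, and the icosahedral group attains $6$. Together with [CS1–CS3], Theorem A answers Rubinstein's question (see [CS3]): a finite group with $\alpha_{\bar G}(\mathbb P^{n-1})>1$ exists exactly for $n\in\{2,3,4,5,6,9\}$.

The proofs use the classification of finite simple groups, published character tables and degree lists, and the computation for sporadic groups in [CS4]. The use of Gluck's bound to estimate symmetric powers follows [Ti]. The use of minimal log canonical centres follows [CS1–CS3].

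## 2. Producing semi-invariants

Let $\chi$ be the character of $V$, and let $h_d$ be that of $\mathrm{Sym}^dV$. Then $\sum_d h_d(g)t^d=\det(1-tg)^{-1}$. We take $G$ unitary.

**Lemma 2.1.**

1. *If $L\lhd G$ has an invariant of degree $d$ and $\bar G/\bar L$ is abelian, then $G$ has a semi-invariant of degree $d$.*
2. *If $G_0\subset G$ has index $r$, then $d(G)\le r\,d(G_0)$.*
3. *Suppose $G$ permutes the factors of $V=\bigotimes V_i$, and the stabiliser of each factor has a semi-invariant of degree $d$ on it. Then $G$ has a semi-invariant of degree $d$.*

*Proof.* For (1), take an eigenvector in the space of $L$-invariants. For (2), multiply translates. For (3), choose the semi-invariants $f_i$ compatibly along orbits, and take $\bigotimes f_i\in\bigotimes\mathrm{Sym}^dV_i^*\subset\mathrm{Sym}^dV^*$. ∎

**Lemma 2.2.** *Suppose $K\subset G$ has $r$ double cosets and acts on some line of $V$ by a character of order dividing $e$. Then $G$ has an invariant of degree at most $er$.*

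*Proof.* Let $x$ be a unit vector on the line. The function $\langle gx,x\rangle^e$ takes at most $r$ distinct nonzero values. By the Vandermonde determinant, $\sum_g\langle gx,x\rangle^{ej}\ne0$ for some $1\le j\le r$. Hence $\sum_g(gx)^{ej}\neq0$. ∎

For $0<r<1$ put $\kappa=\frac12\log\frac{1+r}{1-r}$. The function $c\mapsto\log(1+r^2-2rc)$ is concave, so it lies above its chord on $[-1,1]$. Applying this to each eigenvalue of a unitary matrix $g$ gives
$$|\det(1-rg)|^{-1}\le(1-r^2)^{-n/2}e^{\kappa\operatorname{Re}\operatorname{tr}g}.\tag{1}$$

**Lemma 2.3.** *Let $\bar\Gamma\lhd\bar G$ be irreducible, with $\bar G/\bar\Gamma$ abelian. Suppose $|\chi|\le\tau$ on $\bar\Gamma\setminus\{1\}$. Then $d(G)\le n$ provided that*
$$|\bar\Gamma|\le C(n,\tau):=\frac{1.92^n}{4\sqrt n\,(1+2^\tau\tau^{-5/2})}.$$
*For $n\ge90$, each of the following also suffices:*

* (a) $\tau=0.79n$ *and* $8|\bar\Gamma|\le n^2\,1.11^n$;
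* (b) $\tau=0.95n$ *and* $4|\bar\Gamma|\le n^2\,3^{n/40}$;
* (c) $\tau=0.975n$ *and* $4|\bar\Gamma|\le n^2\,3^{n/80}$.

*Proof.* It suffices to find a nonzero $\bar\Gamma$-fixed vector in $\mathrm{Sym}^nV\otimes\det^{-1}$. For this it is enough that $h_n(1)>\sum_{g\ne1}|h_n(g)|$. We have $h_n(1)=\binom{2n-1}{n}\ge4^n/(4\sqrt n)$.

Put $I(x)=\frac1\pi\int_0^\pi e^{x\cos\theta}d\theta$. Cauchy's formula and (1) give
$$|h_n(g)|\le\big(r\sqrt{1-r^2}\big)^{-n}I(\kappa|\chi(g)|).$$
The function $I$ is a power series in $x^2$ with positive coefficients, so $(I(x)-1)/x^2$ is increasing. Since $\sum_{\bar\Gamma}|\chi|^2=|\bar\Gamma|$, we obtain
$$\sum_{g\ne1}|h_n(g)|<|\bar\Gamma|\,\big(r\sqrt{1-r^2}\big)^{-n}\big(1+I(\kappa\tau)/\tau^2\big).$$
Finally, $1-\cos\theta\ge2\theta^2/\pi^2$ gives $I(x)\le e^x\sqrt{\pi/(8x)}$. Take $r=3/5$ for the first assertion and (a), and $r=1/2$ for (b) and (c). ∎

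**Lemma 2.4.** *Suppose every $g\in G$ has a real characteristic polynomial or satisfies $|\chi(g)|\le\tau$. If $\frac52|G|<(5/3)^{(n-\tau)/2}$, then $G$ has an invariant of positive degree at most $n$.*

*Proof.* Otherwise the Molien series at $t=1/4$ is at most $1+\sum_{d>n}2^{n+d-1}4^{-d}=3/2$. In Molien's formula, elements with real characteristic polynomial contribute positive terms. Applying (1) to the other elements gives
$$(4/3)^n\le|G|\Big(\tfrac32+(16/15)^{n/2}(5/3)^{\tau/2}\Big)\le\tfrac52|G|\,(16/15)^{n/2}(5/3)^{\tau/2}.$$
This contradicts the hypothesis. ∎

## 3. Almost quasisimple groups

**Proposition 3.1.** *If $n\ge8$ and $G$ has an irreducible quasisimple normal subgroup $L$, then $d(G)\le n$.*

The proof takes the rest of this section. Put $S=L/Z(L)$, so that $S\subset\bar G\subset\operatorname{Aut}S$. We use ATLAS notation.

### Step 1. Reductions

If $L$ preserves a quadratic form, that form is unique up to a scalar, so $d(G)\le2$. **We therefore assume that $V$ is not orthogonal for $L$.** By [Vi], all representations of the following simple groups are orthogonal: $\mathrm{Sp}_{2m}(2^f)$, $\Omega^\pm_{4m}(2^f)$, $\mathrm P\Omega_8^+(q)$ and ${}^3D_4(q)$.

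If $S$ is sporadic or the Tits group, then $L$ has an invariant of degree at most $n$ by [CS4, §2 and Appendix A]. Since $|\mathrm{Out}\,S|\le2$, Lemma 2.1(1) applies.

In the other cases put $\bar\Gamma=S$ if $\bar G/S$ is abelian, and $\bar\Gamma=\bar G\cap\operatorname{Inndiag}S$ otherwise. Then $\bar G/\bar\Gamma$ is abelian. Indeed, the alternative is that $S=\mathrm P\Omega_8^+(q)$ and $\bar G$ contains a triality automorphism. This automorphism must fix the central character of $V$, which forces $L=S$. Then $V$ would be orthogonal.

### Step 2. Symplectic Weil modules and $L_2(q)$

Let $p$ be an odd prime. The Weil modules of $\mathrm{Sp}_{2m}(p)$ are the spaces of even and odd functions on $\mathbb F_p^m$. Those of $\mathrm{Sp}_{2m}(p^f)$ are restrictions from $\mathrm{Sp}_{2mf}(p)$.

For $4\mid d$, the invariants of degree $d$ on $\mathbb C[\mathbb F_p^m]$ are spanned by the genus-$m$ complete weight enumerators of self-dual codes in $\mathbb F_p^d$ [NRS]. A self-dual code of length $4$ exists, and its enumerator has nonnegative coefficients. It therefore gives a nonzero quartic invariant on the even module.

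If a genus-one enumerator is nonzero on odd functions, so is the genus-$m$ enumerator of the same code: restrict to functions supported on a coordinate axis. So for the odd module it suffices to find an invariant of $\mathrm{SL}_2(p)$ of degree divisible by $4$.

For $p\ge5$, Molien's formula and the character table of $\mathrm{SL}_2(p)$ show that the space of quartic invariants of the odd module has dimension
$$\frac1{24}\left(p+8\left(\frac{-3}p\right)-3\left(\frac{-1}p\right)-6\left(\frac{-2}p\right)\right).$$
This is positive unless $p=5,11,17$. For $p=17$, the space of invariants of degree $8$ has dimension
$$\tfrac{6435}{2448}+\tfrac{35}{16}+\tfrac38-\tfrac28+\tfrac1{17}=5.$$
For $p=3,5,11$ there is an invariant of degree $12$: respectively a twelfth power, the icosahedral form, and the fourth power of Klein's cubic. For these three primes, an odd module with $n\ge8$ has $n\ge12$. The outer automorphism groups are abelian, so all symplectic Weil modules are settled.

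Two further families of modules of $\mathrm{SL}_2(q)$ can be non-orthogonal.

* If $n=q+1$, the module is monomial, and the product of the coordinates is invariant.
* Let $n=q-1$, with $q\ge9$ odd and $V$ faithful. In Molien's formula for degree $4$, only elements of projective order at most $4$ contribute. Orders $1,2,3,4$ contribute at least $\frac{q+2}{12}$, $\frac{q-1}8$, $-\frac43$, $-\frac12$ respectively. The sum is positive.

Lemma 2.1(1) applies in both cases.

### Step 3. Linear and unitary Weil modules

For $\mathrm{SL}_m(2)$ and $\mathrm{SL}_m(3)$ the Weil modules are orthogonal. The other non-orthogonal Weil characters extend to $\mathrm{GL}_m(q)$ (for $\epsilon=1$) or $\mathrm{GU}_m(q)$ (for $\epsilon=-1$) as
$$\chi(g)=\frac{\epsilon^m}{q-\epsilon}\sum_{z^{q-\epsilon}=1}\alpha(z)(\epsilon q)^{\dim\ker(g-z)},$$
where $\alpha$ is a linear character. Hence we may take $\tau=n/q+2$.

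For $q\ge3$, $m\geq 3$ and $n\geq 8$, the order formulas give $|\bar\Gamma|\le C(n,n/q+2)$ except for $L_3(4)$, $U_3(4)$, $U_3(5)$ and $U_4(3)$. The tightest case is $|U_5(3)|<3\cdot10^{11}<C(60,22)$. The four exceptions and $U_5(2)$ are treated in Step 6.

Now consider $\mathrm{SU}_m(2)$ with $m\ge6$, and put $U=\mathbb F_4^m$. Let $\Omega$ be the faithful irreducible module of the extraspecial group $2^{1+2m}$ attached to $U$. The Weil modules $V_\alpha$ are the eigenspaces in $\Omega$ of a generator $z$ of $Z(\mathrm{GU}_m(2))$.

Each Hermitian self-dual code $C\subset\mathbb F_4^6$ gives a maximal abelian subgroup, lying over $U\otimes C$, of the extraspecial group acting on $\Omega^{\otimes6}$. Its eigenlines form an affine space, on which $z^{\otimes6}$ acts with fixed-point-free linear part. So exactly one eigenline $\ell_C$ is fixed. The perfect group $\mathrm{SU}_m(2)$ acts trivially on each $\ell_C$, and $M=\mu_3\wr S_6$ permutes these lines.

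If $C\cap C'$ has codimension $j$ in $C$, then unit vectors in $\ell_C$ and $\ell_{C'}$ have inner product of modulus at most $2^{-mj}$. For $j=1,2,3$ there are $42$, $336$, $512$ such codes $C'$. Since $m\ge6$, the Gram matrix is strictly diagonally dominant, so the lines are independent.

The stabiliser of the hexacode in $M$ is the perfect group $3.A_6$. Hence the span of the lines contains $\operatorname{Ind}_{3.A_6}^M1$, and therefore every linear character of $M$. It thus meets $\mathrm{Sym}^6V_\alpha$ nontrivially for every $\alpha$. Since $\mathrm{Out}\,S\subset S_3$, Lemma 2.1 gives $d(G)\le12<n$.

### Step 4. Alternating groups

Let $S=A_m$, and suppose first that $n>250$. Then $V$ is a spin module, or half of the Specht module of a self-conjugate partition.

By the character formulas of Frobenius and Schur, $\chi$ is real outside a single cycle type $\mu$ with distinct parts. An element of another cycle type has no power of type $\mu$, so its characteristic polynomial is real. On type $\mu$, the centraliser bound gives $|\chi|^2\le\prod\mu_i\le3^{m/3}$.

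We also have $n\ge2^{\lceil(m-\sqrt m)/2\rceil-1}$. For spin modules this follows from the degree of the basic spin module. For a self-conjugate shape, count the standard tableaux in which mirror-image boxes are filled consecutively, in either order.

Lemma 2.4 now applies to $L$ with $\tau=3^{m/6}$. Use $n\ge251$ for $m\le22$, and the exponential bound for $m\ge23$. Lemma 2.1(1) then gives $d(G)\le n$.

Now let $n\le250$. By [HM], either $m\le13$, or $V$ is basic spin with $m=14,15$. The basic spin modules with $11\le m\le15$ have invariants as follows.

* For $m=14,15$ and $n=64$, use the octic invariant of a half-spin module of $\mathrm{Spin}_{14}$.
* For $m=12,13$ and $n=32$, use the quartic invariant of a half-spin module of $\mathrm{Spin}_{12}$.
* For $m=11$ and $n=16$, the $\mathrm{Spin}_{10}$-equivariant quadratic map $\mathbb C^{16}\to\mathbb C^{10}$ maps onto the null cone. Composing it with the cubic invariant of $A_{11}$ gives a nonzero sextic.

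The other cases with $m\le13$ are treated in Step 6.

### Step 5. The other modules of groups of Lie type

We use Gluck's bounds [Gl], extended to exceptional covers in [GM]. For noncentral $g\in L$ they give $|\chi(g)|\le\gamma n$ with $\gamma=19/20$. If $q\ge7$ and $S$ is not a Suzuki or Ree group, one may take $\gamma=1/(\sqrt q-1)$.

For $g\in\bar\Gamma\setminus S$, Schur's lemma gives
$$\frac{|\chi(g)|^2}{n^2}=\frac1{|L|}\sum_{h\in L}\frac{\chi([g,h])}n\le\gamma+\frac{1-\gamma}{[S:C_S(g)]}.$$
The index is at least $80$ in all cases needed below. So the bound on $\tau$ in Lemma 2.3(a) holds when the second value of $\gamma$ is available. The bound in (b) holds when $\bar\Gamma=S$, and the bound in (c) holds otherwise.

We combine these with the lower bounds for degrees in [LS, TZ, Lü]. In particular, a non-Weil module has degree at least
$$\frac{(q^m-\epsilon)(q^{m-1}-q^2)}{(q-\epsilon)(q^2-1)}\quad\text{for }\mathrm{SL}^\epsilon_m(q),\ m\ge5,$$
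$$\frac{(q^m-1)(q^m-q)}{2(q+1)}\quad\text{for }\mathrm{Sp}_{2m}(q),\ m\geq 2,\ q\text{ odd}.$$
The exceptions are $\mathrm{SL}_6(2)$, with degrees $217,588,\dots$, and $\mathrm{SL}_6(3)$, with degrees at least $6292$.

For $q\ge7$, excluding Suzuki and Ree groups, condition (a) always holds. The smallest cases are $L_3(7)$, $S_4(7)$ and $U_3(8)$, where $n\ge96$, $126$ and $133$ respectively.

For the remaining groups, let $\mathcal A$ be the list
$$\begin{gathered}L_3(3),\ L_3(4),\ L_3(5),\ L_4(3),\ U_3(3),\ U_3(4),\ U_3(5),\ U_4(2),\ U_4(3),\ U_5(2),\ U_6(2),\\ S_4(5),\ S_6(2),\ S_6(3),\ O_7(3),\ O_{10}^-(2),\ G_2(3),\ G_2(4),\ Sz(8),\ Sz(32).\end{gathered}$$
If $n\le250$, then $S\in\mathcal A$ by the table of degrees and indicators in [HM].

If $n>250$, compare the degree bounds with (b) or (c). A close case is $U_5(3)$, where $n\ge549$ and
$$4|S|<1.04\cdot10^{12}<549^2\cdot3^{549/40}.$$
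The inequality can fail only if $S\in\mathcal A$ and $n<900$, or in the following cases, whose degrees are given in [Lü].

| $S$ | $n$ | $S$ | $n$ |
|---|---|---|---|
| $L_4(4)$ | 272, 357 | $O_8^-(3)$ | 287, 533, 574 |
| $U_4(4)$ | 272, 325 | $O_{10}^+(2)$ | 340 |
| $L_4(5)$ | 403, 496, 650, 806 | $O_{10}^-(3)$ | 2379, 2501 |
| $U_4(5)$ | 273, 378 | $G_2(5)$ | 280 |
| $O_7(5)$ | 651 | $F_4(2)$ | 833 |
| $O_9(3)$, $S_8(3)$ | 780, 820, 861 | ${}^2E_6(2)$ | 1938 |
| $O_8^+(3)$ | 260, 300, 520, 560, 819 | | |

The modules of degree $820$ of $S_8(3)$ are symmetric squares of Weil modules. The determinant is an invariant of degree $40$.

Every other character in the table is real, for one of two reasons.

* It is unipotent, and either the group is classical or the character is the only one of its degree.
* It is semisimple, with Lusztig parameter $s$ conjugate to $s^{-1}$. In these groups an element of the finite torus acts by $-1$ on all simple root groups, so every Gelfand–Graev character is real. A semisimple character is the unique constituent, in its Lusztig series, of the dual of some Gelfand–Graev character. Hence it is real.

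So $L$ preserves a bilinear form, unique up to a scalar. After rescaling its elements, $G$ preserves this form too, and then $|G|\le2|\operatorname{Aut}S|$. Lemma 2.4 applies with $\tau=0$.

### Step 6. The ATLAS cases

There remain $S\in\mathcal A$ with $n<900$, and $A_6,\dots,A_{13}$ with $n\le250$. All their character tables are in [At].

For each non-orthogonal character not yet treated, the tables show that either it occurs in one of the two lists below, or
$$|\chi|\le n/2\ \text{ on }\bar\Gamma\setminus\{1\}\qquad\text{and}\qquad|\bar\Gamma|\le C(n,n/2).$$
In the latter case Lemma 2.3 applies. To check the second inequality, note that $C(n,n/2)$ increases in this range and exceeds the following values.

| $n$ | 15 | 20 | 21 | 24 | 36 | 45 | 64 |
|---|---|---|---|---|---|---|---|
| bound | 500 | 6000 | 9000 | $3\cdot10^4$ | $3.4\cdot10^6$ | $8\cdot10^7$ | $5\cdot10^{10}$ |

The close cases are $A_6$ at $n=15$, $A_7$ at $20$, $U_3(3)$ at $21$, $A_8$ and $L_3(4)$ at $24$, and $U_4(3)$ at $36$. We always have $|\bar\Gamma|<3\cdot10^{10}$, except for $O_{10}^-(2)$, where $n=595$.

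In both lists, $d$ is the degree of an invariant of $L$. The first list consists of explicit invariants; bold numbers denote projective representations of that degree.

| $L$ | $n$ | $d$ | invariant |
|---|---|---|---|
| $3.A_6$ | 9 | 3 | determinant on $\mathbf3\otimes\mathbf3'$ |
| $A_7$, $U_4(2)$ | 10 | 4 | determinant on $\mathrm{Sym}^2\mathbf4$ |
| $3.A_7$, $3.L_3(4)$, $3_1.U_4(3)$ | 15 | 3 | Pfaffian on $\Lambda^2\mathbf6$ |
| $3.L_3(4)$, $3_1.U_4(3)$ | 21 | 6 | determinant on $\mathrm{Sym}^2\mathbf6$ |
| $2.U_4(2)$ on $\mathrm{Sym}^3\mathbf4$ | 20 | 8 | invariant of cubic surfaces |
| $U_3(4)\subset2.G_2(4)$ | 12 | 12 | restricted from $6.Suz$ [CS4] |
| $U_3(4)$; $3.U_3(5)$; $U_5(2)$ | 13; 21; 11 | $\le10$; $\le12$; $\le9$ | Lemma 2.2 |
| $3.G_2(3)\subset3.O_7(3)$ | 27 | $\le18$ | Lemma 2.2 |

For the three unitary groups, $K$ is the stabiliser of a maximal isotropic subspace, and $(e,r)=(5,2),(6,2),(3,3)$. For $3.O_7(3)$, take $K=3\times L_4(3){:}2$. Here $27=1+26$ and $(e,r)=(6,3)$.

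The second list records $\langle h_d,1\rangle$, computed from the character table by Molien's formula.

| $L$ | $n$ | $d$ | $\langle h_d,1\rangle$ | $L$ | $n$ | $d$ | $\langle h_d,1\rangle$ |
|---|---|---|---|---|---|---|---|
| $4_1.L_3(4)$ | 8 | 8 | 2 | $L_3(3)$ | 16 | 3 | 1 |
| $2.L_3(4)$ | 10 | 4 | 2 | $U_3(5)$ | 20 | 4 | 2 |
| $U_5(2)$ | 10 | 6 | 1 | $2.U_4(2)$ on $\mathbb S_{(2,1)}\mathbf4$ | 20 | 6 | 6 |
| $6.A_6$ | 12 | 6 | 29 | $2.U_4(3)$ | 20 | 4 | 2 |
| $2.A_7$ | 14 | 4 | 1 | $4.U_4(3)$ | 20 | 8 | 4 |
| $Sz(8)$ | 14 | 4 | 2 | $A_9$ | 21 | 4 | 2 |

This list also includes three restrictions: $A_8\subset A_9$ in degree $21$, and the subgroups $4_2.L_3(4)$ and $2.U_4(2)$ of $4.U_4(3)$ in degree $20$.

For example, in the first entry only elements of projective order $1,2,4,7$ contribute, and
$$\langle h_8,1\rangle=\tfrac{6435}{20160}+\tfrac{35}{64}+\tfrac{9}{16}+\tfrac47=2.$$

For all groups in the two lists, $\mathrm{Out}\,S$ has an abelian subgroup of index at most $2$. Whenever $2d>n$, the group $\bar G/S$ is itself abelian, because it fixes the central character. Lemma 2.1 now completes the proof of Proposition 3.1. ∎

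## 4. Normalisers of Heisenberg groups

Let $n=p^m$, and suppose $G$ normalises the Heisenberg group in $\mathrm{GL}_n(\mathbb C)$. By [NRS], genus-$m$ weight enumerators give the following semi-invariants.

* For $p=2$, the extended Hamming code gives one of degree $8$.
* For odd $p$, a self-dual code of length $4p$ containing $(1,\dots,1)$ gives one of degree $4p$. Such a code exists by Witt's theorem.

For $n\ge8$ this gives $d(G)\le n$, unless $n=9$ or $n=p\ge11$.

### Prime dimension

We count the invariants of degree $p$ of $p^{1+2}\rtimes\mathrm{SL}_2(p)$. Let $T(s)$ be the average of $h_p$ over the coset of $s\in\mathrm{SL}_2(p)$. The eigenvalues in the Weil representation give:

* $T(1)=p^{-2}\big(\binom{2p-1}p+p^2-1\big)$;
* $T(\pm u)=1$ for unipotent $u\ne1$;
* $T(s)=0$ for noncentral $s$ in a nonsplit torus;
* $T(\operatorname{diag}(a,a^{-1}))=\big(\frac ap\big)\binom{2k}k$ for $a\ne1$, where $k=(p-1)/\operatorname{ord}a$.

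For $p=11$, the average of $T$ is $\frac{2916-252}{1320}+\frac{12-4}{10}+\frac2{11}=3$.

For $p\ge13$, a nonresidue $a\ne-1$ has $k\le(p-1)/4$. So the average is at least
$$\frac{p^{-2}\binom{2p-1}p-2^{p-1}}{p^3-p}-2^{(p-7)/2}>0.$$
Hence $d(G)\le p$.

### Dimension nine

Put $R_d=\mathrm{Sym}^dV^*$ and $P=2^{1+4}_-\lhd H$. The groups $H$ and $G_1$ are perfect, and $H$ is transitive on the $80$ nonzero vectors of $\mathbb F_3^4$. Consequently:

$(*)$ *$E$ acts trivially on every $\bar G_1$-module of dimension less than $80$.*

**Lemma 4.1.**

1. *$d(G_1)=d(G_2)=12$.*
2. *The $G_1$-module $R_2$ is irreducible, and $R_3$ has two irreducible summands, of dimensions $5$ and $160$.*
3. *Every $G_1$-submodule of $R_4$ has dimension divisible by $45$, and every submodule of $R_5$ has dimension divisible by $9$.*
4. *$R_6$ has no $G_1$-submodule of dimension $6$ or $7$.*
5. *The five cubics spanning $R_3^E$ are algebraically independent, and their common zero locus in $\mathbb P^8$ has dimension at most $4$.*

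*Proof.* For $3\nmid d$, the module $R_d$ is the tensor product of $V$ or $V^*$ with an $H$-module $M_d$. Expanding $\det(1-tg)^{-1}$, and averaging over $E$ where needed, gives the following traces on $P$.

| | $1$ | $-1$ | 10 other involutions | 20 elements of order 4 | dimension of $P$-invariants |
|---|---|---|---|---|---|
| $V$ | 9 | 1 | −3 | 1 | 0 |
| $M_2$, $R_3^E$ | 5 | 5 | −3 | 1 | 0 |
| $M_4$ | 55 | 15 | −13 | 3 | 0 |
| $R_6^E$ | 43 | 35 | 15 | 3 | 9 |
| $R_9^E$ | 310 | 70 | −50 | 6 | 0 |

The group $A_5$ has orbits of lengths $5$ and $10$ on the nontrivial linear characters of $P$. So an irreducible $H$-module is of one of three kinds:

* a module of $A_5$;
* a module on which $-1$ acts trivially and $P$ does not, of dimension divisible by $5$;
* the tensor product of the $4$-dimensional Weil module $W_4$ with a module of $A_5$.

In particular, $M_2$ and $R_3^E$ are irreducible, and $R_3^E$ is the sum of five $P$-eigenlines.

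Let $u\in\mathrm{SL}_2(3)$ have order $3$. The group $H$ contains $(u,u)$ and $(u,-u)$ from $\mathrm{SL}_2(3)^2\subset\mathrm{Sp}_4(3)$. The trace of $(u,-u)$ on $R_3^E$ is $\pm\sqrt{-3}$, so $R_3^E$ is not self-dual. The squares of the five eigenlines therefore span a module induced from a nontrivial character of $A_4$. This is the irreducible $5$-dimensional module of $A_5$.

If $s\in H$ has order $5$, then $h_6(s)=-2$ and $h_6(-s)=0$. So $s$ has trace $-1$ on $(R_6^E)^P$, and this $A_5$-module is $\mathbf4\oplus\mathbf5$. Thus $G_1$ has no invariants of degree $3$, $6$ or $9$. With the weight enumerator of degree $12$, this proves (1). Each constituent of $R_6^E$ has dimension $4$ or a multiple of $5$. With $(*)$, this proves (4).

The $(-1)$-eigenspace of $-1$ in $M_4$ has dimension $20$. The element $(u,u)$ has trace $2$ on it, and trace $-2$ on $W_4$. So this eigenspace is $W_4\otimes\mathbf5$, which is irreducible. This proves (3).

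Each nontrivial character of $E/Z(E)$ occurs twice in $R_3$. Its stabiliser in $H$ has order $24$, so it contains a Sylow $2$-subgroup $Q_8$ of its stabiliser in $\mathrm{Sp}_4(3)$. Write $V=\mathbb C^3\otimes\mathbb C^3$, with this $Q_8$ acting on the second factor. Cauchy's decomposition of $R_3$ identifies the weight space with the Hesse pencil of the second factor, on which $Q_8$ is irreducible. This proves (2).

On the fixed $\mathbb P^4$ of $-1$, the five cubics restrict to $y_0^3+2\sum_{i=1}^4y_i^3$ and $y_0y_i^2+2y_jy_ky_l$, where $\{i,j,k,l\}=\{1,2,3,4\}$. Up to scalars these are the partial derivatives of the Burkhardt quartic. That quartic has nonzero Hessian and exactly $45$ singular points. This proves (5). ∎

**Lemma 4.2.** *Let $\bar G=\mathbb F_3^4\rtimes K$ be primitive, where $K\subset\mathrm{Sp}_4(3)$ is a proper subgroup not conjugate to $H$. Then $d(G)\le6$.*

*Proof.* The maximal subgroups of $\mathrm{Sp}_4(3)$ are two parabolic subgroups, $\mathrm{SL}_2(3)\wr S_2$, $2.S_6$ and $H$. Primitivity excludes the parabolic subgroups. The wreath product gives the determinant on $\mathbb C^3\otimes\mathbb C^3$. All representations of $S_6$ are orthogonal, so $2.S_6$ preserves a quadratic form in the five cubics. This sextic is nonzero by Lemma 4.1(5).

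Now let $K\subsetneq H$. If $K$ is intransitive on the five eigenlines, multiply the cubics in an orbit of length at most $2$. Otherwise its image in $A_5$ has order $5$, $10$ or $60$. In the first two cases $K$ fixes a nonzero vector of $\mathbf5\subset R_6^E$. In the last case its image in $H/\{\pm1\}=2^4{:}A_5$ is isomorphic to $A_5$, which again preserves a quadratic form in the cubics. ∎

## 5. The new exceptional singularity

**Proposition 5.1.** *The singularity $\mathbb C^9/G_1$ is exceptional.*

*Proof.* Suppose $D\sim_{\mathbb Q}-K_{\mathbb P^8}$ is effective and invariant, and has log canonical threshold $\lambda\le1$. Let $Z$ be a minimal log canonical centre of $(\mathbb P^8,\lambda D)$. Put $k=\dim Z$.

By equivariant tie-breaking and Nadel vanishing (see [CS2, §2]), distinct translates of $Z$ are disjoint, and the ideal sheaf $\mathcal I$ of their union satisfies
$$H^i(\mathcal I(m))=0\qquad(i\ge1,\ m\ge1).$$
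For $m=1$ this makes $V^*$ the direct sum of the spaces $H^0(\mathcal O_{gZ}(1))$. Since $R_2$ is irreducible, $G_1$ is primitive. Hence $Z$ is invariant. Lemma 4.1(1) then gives $1\le k\le6$.

By Kawamata subadjunction, $Z$ is normal with rational singularities, and $K_Z\cdot\mathcal O(1)^{k-1}\le0$. Kodaira vanishing gives $H^i(\mathcal O_Z(m))=0$ for $m<0$ and $i<k$.

**Numerical constraints.** Put $q_m=h^0(\mathcal I(m))$ and $\beta_i=h^i(\mathcal O_Z)$. Lemma 4.1 gives
$$q_1=q_2=0,\qquad q_3\in\{0,5\},\qquad45\mid q_4,\qquad9\mid q_5,\qquad q_6\notin\{6,7\}.$$
Here $q_3\ge160$ is excluded because $h^0(\mathcal O_Z(3))\ge h^0(\mathcal O_Z(2))=45$. By Lemma 4.1(5), $q_3=0$ if $k\ge5$.

Let $A$ be the homogeneous coordinate ring of $Z$. Write its Hilbert series as $c(t)/(1-t)^{k+1}$, so that
$$c(t)=\sum c_jt^j=(1-t)^{k-8}-(1-t)^{k+1}\sum q_mt^m.$$
The Hilbert function and the Hilbert polynomial agree for $m\ge1$. Therefore $\deg c\le k+1$ and $c_{k+1}=\beta_k-\beta_{k-1}+\dots\pm\beta_1$. Riemann–Roch gives
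$$\sum_j(2j-k-1)c_j=K_Z\cdot\mathcal O(1)^{k-1}\le0.\tag{2}$$

The local cohomology modules of $A$ below the top one are concentrated in degree $0$. So $A$ is Buchsbaum [Sch]. Let $B$ be its quotient by $k+1$ general linear forms, and put $b_j=\dim B_j$. Then $b_j\le\binom{7-k+j}{j}$. Schenzel's formula [Sch] and the Novik–Swartz theorem [NS, Theorem 2.2] give
$$b_j=c_j+\binom{k+1}j(\beta_{j-2}-\beta_{j-3}+\dots\pm\beta_1),$$
$$\dim(\operatorname{Soc}B)_j\ge\binom{k+1}j\beta_{j-1}\qquad(2\le j\le k).$$
Since $b_3\le c_3+q_3$, we have $\beta_1=0$ whenever $k\ge4$.

*Case $k\le2$.* For $k=1$ we get $c_3=84-q_3\ne0$, which is impossible. For $k=2$, the vector $c=(1,6,21,56-q_3)$ violates (2).

*Case $k=3$.* Here $c=(1,5,15,35-q_3,c_4)$, so (2) gives $c_4\le-12$. But $4\beta_2\le b_3\le35$, so $c_4\ge-\beta_2\ge-8$.

*Case $k=6$.* The socle bounds give $\beta_2=\beta_3=\beta_4=0$. So $c_j=b_j\ge0$ for $j\le6$, which forces $q_4=q_5=0$. Thus $c=(1,2,3,4,5,6,7-q_6,c_7)$, with $7c_7\ge-7\beta_5\ge-c_6$. Now (2) gives $4c_6\le7$. Hence $q_6\in\{6,7\}$, a contradiction.

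*Case $k=4$.* Here $c_3=20-q_3$ and $c_4=35+5q_3-q_4$. We have $10\beta_2\le c_3$ and $b_4=c_4+5\beta_2\ge5\beta_3$. Hence $c_4\ge-10$ and $c_4+5c_5\ge0$.

Inequality (2) reads $c_3+3c_4+5c_5\le27$, so $c_4\le6$. Since $45\mid q_4$, we get $q_3=0$ and $c_4=-10$. Then $\beta_2=2$ and $b_4=\beta_3=b_5=0$. Thus
$$c=(1,4,10,20,-10,2).$$

*Case $k=5$.* The socle bound gives $\beta_2=0$. Then $b_4=c_4=15-q_4$, so $q_4=0$ and $\beta_3\le1$. Inequality (2) reads $2c_5+3c_6\le0$.

If $\beta_3=0$, then $c_5\ge6\beta_4$ and $c_6\ge-\beta_4$. This forces $c_5=0$, so $q_5=21$, which is impossible.

So $\beta_3=1$. Then all of $B_4$ lies in the socle, and $b_5=\beta_4=b_6=0$. Thus
$$c=(1,3,6,10,15,-6,1).$$

**The two remaining Hilbert series.** In both cases $q_{k-1}=0$ and $\beta_{k-2}\le2$. The Hilbert polynomial vanishes at $-2$ and equals $\pm30$ at $-3$. Therefore $H^{k+1}(\mathcal I(-2))=0$, and $W=H^{k+1}(\mathcal I(-3))$ has dimension $30$.

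Consider the exact Koszul complex with terms $\Lambda^iV^*\otimes\mathcal I(6-i)$ for $9\ge i\ge0$. Its hypercohomology spectral sequence is equivariant and converges to zero. The term $W$ lies in the column $i=9$, so it receives no differential. By the vanishings above, the only differential from $W$ that can be nonzero is $d_3$. This gives an injection of $\bar G_1$-modules
$$W\hookrightarrow\Lambda^6V^*\otimes H^{k-2}(\mathcal O_Z).$$
By $(*)$, $E$ acts trivially on $W$ and on $H^{k-2}(\mathcal O_Z)$. But $\dim(\Lambda^6V^*)^E=(84+80\cdot3)/81=4$. Hence $30\le8$, a contradiction. ∎

## 6. Proofs of the theorems

We prove Theorem B and the inequality in Theorem C together, by induction on $n$. The case $n=1$ is trivial.

**Proof of Theorem B.** The case $n=7$ is in [CS2, §5], so let $n\ge8$. By the standard reduction (see [GT]), after adjoining scalars one of the following holds:

1. $G$ has an irreducible quasisimple normal subgroup;
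2. $G$ has an irreducible normal Heisenberg subgroup;
3. $G$ permutes transitively the factors of $V=A^{\otimes k}$, where $k\ge2$ and $a=\dim A\ge2$.

Cases 1 and 2 were settled in Sections 3 and 4. In case 3, use the determinant if $k=2$, and Cayley's quartic hyperdeterminant if $(a,k)=(2,3)$. Otherwise Lemma 2.1(3) and Theorem C in dimension $a$ give $d(G)\le6a\le a^k$. ∎

**Proof of Theorem C.** If $V$ is reducible, apply induction to a summand. If $V$ is irreducible but imprimitive, apply induction to the stabiliser of a block and multiply the translates of its semi-invariant.

So let $G$ be primitive. Write $V=\bigotimes V_i$, where the projective action on each $V_i$ is primitive and tensor-indecomposable. Put $n_i=\dim V_i$. Call $V_i$ *bad* if it has no semi-invariant of degree at most $n_i$.

By Theorem B, a bad factor has $n_i\in\{2,3,4,5,6,9\}$. It has a semi-invariant of degree
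$$12\ \text{ if }n_i\in\{2,3,6,9\},\qquad24\ \text{ if }n_i=4,\qquad20\ \text{ if }n_i=5.$$
For $n_i=2$ this is classical, and for $n_i=6$ it is in [CS2, §3]. The other Heisenberg cases are covered by Section 4. The remaining non-orthogonal quasisimple groups, from the lists of Blichfeldt and Brauer, have classical invariants of the following degrees.

* In dimension $3$: degree $4$ for $L_2(7)$, and degree $6$ for $3.A_6$.
* In dimension $4$: degree $4$ for $2.A_5$ and $\mathrm{SL}_2(7)$, degree $8$ for $2.A_6$ and $2.A_7$, and degree $12$ for $\mathrm{Sp}_4(3)$.
* In dimension $5$: degree $3$ for $L_2(11)$, and degree $4$ for $U_4(2)$.

Let $\delta$ be the least common multiple of the degrees $12$, $20$, $24$ attached to the bad factors. Let $n'$ be the product of their dimensions. Then $\delta=1,12,20,24,60,120$ forces $n'\ge1,2,5,4,10,20$ respectively. So $\delta\le6n'$. Taking powers and applying Lemma 2.1(3) gives $d(G)\le\delta\,n/n'\le6n$.

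For sharpness let $n=2k$, and take $G=(\mu_N\cdot2.A_5)\wr S_k$ with $N>12k$. A semi-invariant of degree less than $N$ is homogeneous in each block of two variables, and these $k$ degrees are equal. Since $d(2.A_5)=12$, its total degree is at least $12k=6n$. ∎

**Proof of Theorem A.** By Proposition 5.1, the group $\bar G_1$ gives an exceptional singularity, and hence so does the larger group $\bar G_2$.

Conversely, suppose $V/G$ is exceptional. Then $G$ is primitive and $d(G)>n$. By Theorem B it suffices to show that $G$ is tensor-indecomposable. We extend the Segre argument of [CS1].

Suppose $G$ preserves $V=A\otimes B$, with $2\le a=\dim A\le b=\dim B$. The locus of matrices of rank less than $a$ is invariant and has codimension $b-a+1$. Let $f$ be an $a\times a$ minor, and put
$$D=\frac b{|G|}\sum_{g\in G}g^*\operatorname{div}f.$$
This invariant divisor has degree $ab=n$. Its multiplicity along that locus is at least $b>b-a+1$. So $(\mathbb P^{n-1},D)$ is not log canonical, a contradiction. ∎
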